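\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\rest}{{\restriction}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\rng}{\mathrm{rng}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\Lo}{\mathcal{L}^0}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\QED}{~$\blacksquare$\medskip}
\newcommand{\Proof}{\noindent{\sc Proof}: }
\newcommand{\Definition}{\medskip\noindent{\sc Definition}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\begin{center}
{\bf\LARGE On the metrizability of pointwise compact sets of measurable functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We prove in ZFC that a pointwise compact set of measurable functions on a
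probability space is metrizable if no two of its members agree almost
everywhere. This solves a problem of A.~Bellow. The result comes from a
subsequence theorem valid for all probability measures, and it fails for
countably compact sets.
\end{abstract}

This paper gives a positive solution of Bellow's problem on pointwise compact
sets of measurable functions, using no additional axioms. Section 1 describes
the problem and collects the tools. Section 2 shows that if such a set contains
a closed set which maps onto $2^{\omega_1}$, then it contains one whose members
all agree outside a single null set. In section 3 we deduce a subsequence
theorem, the solution of the problem (Theorem \ref{bellow}), and the fact that
$C_p(Z)$ is pre-Radon for every compact $Z$. Section 4 shows that compactness
cannot be weakened to countable compactness.

Except in section 4, $(X,\Sigma,\mu)$ is an arbitrary probability space. We
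write $\Lo$ for the set of $\Sigma$-measurable functions from $X$ to $\R$.
Functions which agree almost everywhere are {\em not} identified. Subsets of
$\R^X$ carry the topology of pointwise convergence, and the words ``compact'',
``closed'' and ``cluster point'' refer to it. Convergence in measure is given
by the pseudometric
$$d(f,g)=\int\min(1,|f-g|)\,d\mu .$$
Compact spaces are Hausdorff. A natural number $j$ is the set
$\{0,\ldots,j-1\}$. For a finite sequence $s\in j^{<\omega}$ we write $|s|$ for
its length, $s\cat i$ for its extension by $i$, and $[s]$ for
$\{z\in j^\omega:s\subseteq z\}$. The cardinal $2^{\aleph_0}$ is denoted by
$\cc$.

\section{Introduction}

We begin with the problem and its history.

\Definition A set $K\subseteq\Lo$ is {\em separated} if any two distinct
members of $K$ differ on a set of positive measure, that is, if $d$ is a metric
on $K$. A set $L\subseteq\Lo$ is {\em flat} if there is one null set outside
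which all members of $L$ agree.
\medskip

Bellow's problem asks whether every compact separated subset of $\Lo$ is
metrizable. It goes back to the papers \cite{I1,I2} of A.~Ionescu Tulcea
(Bellow). It is stated in \cite[463Z]{F2}, and it is the subject of
\cite[Chapter 12]{T2} and \cite[\S536]{F3}. The main known cases are the
following.

\begin{theorem}[Ionescu Tulcea, Fremlin, Talagrand]\label{known}
A compact separated set $K\subseteq\Lo$ is metrizable under each of these
assumptions:
\begin{enumerate}
\item $K$ is convex or sequentially compact {\rm\cite{I1,I2}},
\item $\mu$ is perfect {\rm\cite{F1}},
\item the Continuum Hypothesis or Martin's Axiom holds {\rm\cite{T2,F3}}.
\end{enumerate}
\end{theorem}

The strongest restrictions on a counterexample that we know of are in
\cite[\S536]{F3}. Among other things, its measure would have Maharam type at
least $2^{\aleph_1}$, and its existence would imply
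$\mathrm{cov}(\mathcal M)=\aleph_1<\cc$. None of these results is used below.

One step of our method has a parallel in the theory of measurable filters. Bartoszy\'nski
\cite[Theorem 2.3]{B} proved that a filter on $\omega$ is null exactly when
there is a sequence of finite tests on disjoint blocks, with summable
probabilities, such that each member of the filter passes infinitely many of
them. Our covering by summable finite tests takes place in the space $X$
itself. A test will be a finite set $D$ of functions, and a point $x$ passes it
if the members of $D$ are close to each other at $x$. The work lies in placing
the tests so that every point passes infinitely many, while their probabilities
are summable on a set of positive measure.

\Definition For a nonempty finite $D\subseteq\Lo$ and a nonempty
$L\subseteq\Lo$ put
$$\osc_D(x)=\min\Bigl(1,\max_{f,g\in D}|f(x)-g(x)|\Bigr),$$
$$w(L)=\sup\Bigl\{\int\osc_D\,d\mu:\ D\subseteq L
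\hbox{ is finite and nonempty}\Bigr\}.$$
The function $\osc_D$ increases with $D$, so $w(D)=\int\osc_D\,d\mu$ for finite
$D$. For each $L$ fix an increasing sequence of nonempty finite sets
$D_k(L)\subseteq L$ with $w(D_k(L))\to w(L)$, and let
$$o_L=\lim_{k\to\infty}\osc_{D_k(L)} .$$
Then $o_L:X\to[0,1]$ is measurable and $\int o_L\,d\mu=w(L)$.

\begin{lemma}\label{mono}
If $\emptyset\ne L'\subseteq L\subseteq\Lo$ then $o_{L'}\le o_L$ almost
everywhere.
\end{lemma}
\Proof Let $h=\lim_k\osc_{D_k(L)\cup D_k(L')}$. Then $h\ge\max(o_L,o_{L'})$ and
$\int h\,d\mu\le w(L)=\int o_L\,d\mu$. Hence $h=o_L$ almost everywhere.\QED

The next lemma is the covering argument.

\begin{lemma}\label{tests}
Let $M\subseteq\Lo$, and let $M_n$, $n\in\omega$, be nonempty subsets of $M$.
Suppose that every nonempty relatively open subset of $M$ includes $M_n$ for
infinitely many $n$. Then $\inf_n o_{M_n}=0$ almost everywhere.
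\end{lemma}
\Proof Fix $\gamma>0$. It suffices to show that the set
$$E=\{x\in X:\ o_{M_n}(x)>\gamma\hbox{ for all }n\}$$
is null. By the definition of $o_{M_n}$ there are nonempty finite sets
$D_n\subseteq M_n$ such that the sets
$$E_n=\{x\in E:\ \osc_{D_n}(x)\le\gamma\}$$
satisfy $\mu(E_n)<2^{-n}$. Let $x\in E$ and pick $f_0\in M$. The set
$\{f\in M:|f(x)-f_0(x)|<\gamma/2\}$ is nonempty and open in $M$, so it includes
$D_n$ for infinitely many $n$. For each such $n$ we have $x\in E_n$. Thus every
point of $E$ lies in infinitely many $E_n$, and $\mu(E)=0$ by the
Borel--Cantelli lemma.\QED

Families as in Lemma \ref{tests} are supplied by the standard construction of
irreducible maps.

\begin{lemma}\label{irred}
Let $\psi:Z\to Y$ be a continuous surjection between compact spaces. There is a
closed $M\subseteq Z$ with $\psi[M]=Y$ such that every nonempty relatively open
$U\subseteq M$ includes $M\cap\psi^{-1}[V]$ for some nonempty open
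$V\subseteq Y$.
\end{lemma}
\Proof By compactness and Zorn's lemma there is a minimal closed set $M$
meeting every fibre of $\psi$. Given $U$, take
$V=Y\setminus\psi[M\setminus U]$.\QED

The last lemma of this section is essentially known; compare \cite{T2} and
\cite[\S536]{F3}. We prove it in the form we need.

\begin{lemma}\label{cube}
Let $(f_n)_{n\in\omega}$ be a pointwise bounded sequence in $\Lo$ with no
almost everywhere convergent subsequence. Then some compact set of cluster
points of $(f_n)$ in $\R^X$ maps continuously onto $2^{\omega_1}$.
\end{lemma}
\Proof For an infinite $A\subseteq\omega$ let
$$u_A=\limsup_{n\in A}f_n,\qquad l_A=\liminf_{n\in A}f_n,\qquad
v(A)=\int(\arctan u_A-\arctan l_A)\,d\mu .$$
If $B$ is infinite and $B\setminus A$ is finite, then
$l_A\le l_B\le u_B\le u_A$. Choose infinite sets
$\omega=A_0\supseteq A_1\supseteq\cdots$ with
$$v(A_{k+1})\le 2^{-k}+\inf\{v(B):B\subseteq A_k\hbox{ is infinite}\},$$
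and an infinite $A$ such that every $A\setminus A_k$ is finite. For every
infinite $B\subseteq A$ and every $k$,
$$v(B)=v(B\cap A_k)\ge v(A_{k+1})-2^{-k}\ge v(A)-2^{-k}.$$
Hence $v(B)=v(A)$, and so $l_B=l_A$ and $u_B=u_A$ almost everywhere.

Since $(f_n)_{n\in A}$ does not converge almost everywhere, there are rationals
$a<b$ for which $E=\{x:l_A(x)<a,\ u_A(x)>b\}$ has positive measure. For
$x\in X$ put
$$S_x^0=\{n:f_n(x)\le a\},\qquad S_x^1=\{n:f_n(x)\ge b\}.$$
We choose points $x_\xi$, $\xi<\omega_1$, so that the set
$$B_p=A\cap\bigcap_{\xi\in\dom(p)}S_{x_\xi}^{p(\xi)}$$
is infinite for every finite partial function $p$ from $\omega_1$ to $2$. At
stage $\xi$ there are only countably many $p$ with $\dom(p)\subseteq\xi$. So we
can take $x_\xi\in E$ at which $l_{B_p}=l_A$ and $u_{B_p}=u_A$ for all these
$p$. Then $B_p\cap S^0_{x_\xi}$ and $B_p\cap S^1_{x_\xi}$ are infinite, as
required.

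Let $C$ be the set of cluster points $f$ of $(f_n)$ such that
$f(x_\xi)\notin(a,b)$ for all $\xi$. It is compact. Define a continuous map
$\Phi:C\to2^{\omega_1}$ by letting $\Phi(f)(\xi)=0$ exactly when
$f(x_\xi)\le a$. Given $z\in2^{\omega_1}$, take a free ultrafilter on $\omega$
containing $B_p$ for every finite $p\subseteq z$. The limit $f$ of $(f_n)$
along this ultrafilter belongs to $C$, and $\Phi(f)=z$.\QED

\section{Flat subsets of compact sets}

In this section we find large flat subsets of a compact set $K\subseteq\Lo$.
No separation is assumed.

The idea of minimizing the oscillation over a family of closed sets and then
passing to an irreducible map occurs in the work of Talagrand and Fremlin on
the problem; see \cite[\S536]{F3}. There the family has to be closed under
countable decreasing intersections. Ours is not. Instead we minimize
approximately at every node of a tree, with summable errors, and combine the
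choices by a fusion of the kind used for Sacks forcing.

\begin{theorem}\label{main}
Let $K\subseteq\Lo$ be compact, let $2\le j<\omega$, and let
$\varphi:K\to j^\omega$ be a continuous surjection. For every $\varepsilon>0$
there are $n\in\omega$ and $f_0,\ldots,f_{j-1}\in K$ such that
\begin{enumerate}
\item $\varphi(f_i)(n)=i$ for all $i<j$,
\item $w(\{f_0,\ldots,f_{j-1}\})<\varepsilon$.
\end{enumerate}
\end{theorem}
\Proof Call $t\in j^{<\omega}$ a {\em full node} of a set
$P\subseteq j^\omega$ if $P$ meets $[t\cat i]$ for every $i<j$. Call $P$
{\em full} if it is closed and nonempty, and every $s$ with
$P\cap[s]\neq\emptyset$ extends to a full node of $P$. If $P$ is full and meets
$[s]$, then $P\cap[s]$ is full. Call $L\subseteq K$ {\em large} if $L$ is closed
and $\varphi[L]$ includes a full set. The set $K$ is large.

It is enough to find a large $L$ with $w(L)<\varepsilon$. Indeed, we can then
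take a full node $t$ of $\varphi[L]$, put $n=|t|$, and choose $f_i\in L$ with
$\varphi(f_i)\in[t\cat i]$.

For $\eta>0$, say that a large set $L$ is {\em $\eta$-steady} if
$$w(L)-w(L')\le\eta\quad\hbox{for every large }L'\subseteq L .$$
Every large set has an $\eta$-steady subset: among its large subsets, take one
on which $w$ is within $\eta$ of its infimum.

Fix positive numbers $\eta_\sigma$, $\sigma\in j^{<\omega}$, with
$(j+1)\sum_\sigma\eta_\sigma<\varepsilon$. By recursion on
$\sigma\in j^{<\omega}$ we choose sets $L_\sigma$ and sequences
$t_\sigma\in j^{<\omega}$ such that
\begin{enumerate}
\item[(a)] $L_\sigma$ is large and $\eta_\sigma$-steady,
\item[(b)] $t_\sigma$ is a full node of $\varphi[L_\sigma]$,
\item[(c)] $L_{\sigma\cat i}\subseteq L_\sigma$ and
$\varphi[L_{\sigma\cat i}]\subseteq[t_\sigma\cat i]$ for $i<j$.
\end{enumerate}
Start with any $\eta_\emptyset$-steady set $L_\emptyset$. Given $L_\sigma$, take
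a full $P\subseteq\varphi[L_\sigma]$ and a full node $t_\sigma$ of $P$. For each
$i<j$ the set $\{f\in L_\sigma:\varphi(f)\in[t_\sigma\cat i]\}$ is large,
because its image includes $P\cap[t_\sigma\cat i]$. Let $L_{\sigma\cat i}$ be an
$\eta_{\sigma\cat i}$-steady subset of it.

We shall show that $w(L_\emptyset)<\varepsilon$.

\begin{claim}\label{fusion}
There are large sets $M_\sigma\subseteq L_\sigma$, $\sigma\in j^{<\omega}$, such
that $\inf_\sigma o_{M_\sigma}=0$ almost everywhere.
\end{claim}
\Proof By (b) and (c), $t_{\sigma\cat i}$ is the longest common initial segment
of two points of $[t_\sigma\cat i]$. Hence
$t_\sigma\cat i\subseteq t_{\sigma\cat i}$. Consequently
$|t_\sigma|\ge|\sigma|$, and
$$\iota(z)=\bigcup_{n\in\omega}t_{z\rest n}$$
defines a continuous map $\iota:j^\omega\to j^\omega$.

For each $\sigma$ the set $P_\sigma=\{\iota(z):z\in[\sigma]\}$ is full. It is
compact and nonempty. If $z\in[\sigma]$ and $\iota(z)\in[s]$, take
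$n\ge\max(|\sigma|,|s|)$. Then $t_{z\rest n}$ extends $s$. It is a full node of
$P_\sigma$, since $\iota$ maps $[(z\rest n)\cat i]$ into
$[t_{z\rest n}\cat i]$ for each $i<j$.

Now consider the compact set
$$Z=\bigcap_{n\in\omega}\ \bigcup_{\sigma\in j^n}L_\sigma .$$
For each $n$, the closed sets $L_\sigma$ with $\sigma\in j^n$ are pairwise
disjoint by (c). So for $f\in Z$ there is a unique $\psi(f)\in j^\omega$ with
$f\in L_{\psi(f)\rest n}$ for all $n$. The map $\psi:Z\to j^\omega$ is
continuous, and it is onto by compactness. By (c) we have
$\varphi(f)=\iota(\psi(f))$ for $f\in Z$.

Apply Lemma \ref{irred} to $\psi$ to obtain $M\subseteq Z$, and put
$$M_\sigma=M\cap L_\sigma=\{f\in M:\psi(f)\in[\sigma]\}.$$
Then $\psi[M_\sigma]=[\sigma]$, so $\varphi[M_\sigma]=P_\sigma$ and $M_\sigma$
is large. Every nonempty relatively open subset of $M$ includes some
$M_\sigma$, and therefore includes $M_\tau$ for all $\tau\supseteq\sigma$. The
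claim now follows from Lemma \ref{tests}.\QED

Define
$$g=\sum_{\sigma\in j^{<\omega}}\Bigl(|o_{L_\sigma}-o_{M_\sigma}|
+\sum_{i<j}|o_{L_\sigma}-o_{L_{\sigma\cat i}}|\Bigr).$$
The sets $M_\sigma$ and $L_{\sigma\cat i}$ are large subsets of $L_\sigma$. By
Lemma \ref{mono} and (a), each such subset $L'$ satisfies
$$\int|o_{L_\sigma}-o_{L'}|\,d\mu=w(L_\sigma)-w(L')\le\eta_\sigma .$$
Hence $\int g\,d\mu\le(j+1)\sum_\sigma\eta_\sigma<\varepsilon$. On the other
hand, for every $\sigma$,
$$o_{L_\emptyset}-o_{M_\sigma}
=\sum_{n<|\sigma|}\bigl(o_{L_{\sigma\rest n}}-o_{L_{\sigma\rest(n+1)}}\bigr)
+\bigl(o_{L_\sigma}-o_{M_\sigma}\bigr)\le g .$$
By Claim \ref{fusion} this gives $o_{L_\emptyset}\le g$ almost everywhere.
Therefore $w(L_\emptyset)\le\int g\,d\mu<\varepsilon$.\QED

With uncountably many coordinates available, the error $\varepsilon$ can be
removed.

\begin{theorem}\label{coord}
Let $K\subseteq\Lo$ be compact, let $Y$ be an infinite separable compact space,
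and let $\Phi=(\Phi_\xi)_{\xi\in\Gamma}:K\to Y^\Gamma$ be a continuous
surjection. Then for all but countably many $\xi\in\Gamma$ there is a flat
compact set $L\subseteq K$ with $\Phi_\xi[L]=Y$.
\end{theorem}
\Proof Let $(y_i)_{i\in\omega}$ be a one-to-one sequence which is dense in $Y$.
For $\xi\in\Gamma$ and $j\ge2$ put
$$\delta(\xi,j)=\inf\bigl\{w(\{f_0,\ldots,f_{j-1}\}):\ f_i\in K\hbox{ and }
\Phi_\xi(f_i)=y_i\hbox{ for }i<j\bigr\}.$$

\begin{claim}
For all $j\ge2$ and $\varepsilon>0$ the set
$\{\xi\in\Gamma:\delta(\xi,j)\ge\varepsilon\}$ is finite.
\end{claim}
\Proof Suppose that it contains distinct elements $\xi_n$, $n\in\omega$. The
set
$$K'=\bigl\{f\in K:\ \Phi_{\xi_n}(f)\in\{y_0,\ldots,y_{j-1}\}
\hbox{ for all }n\bigr\}$$
is compact. For $f\in K'$ let $\varphi(f)(n)$ be the $i$ with
$\Phi_{\xi_n}(f)=y_i$. Then $\varphi:K'\to j^\omega$ is a continuous
surjection, and Theorem \ref{main} gives an $n$ with
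$\delta(\xi_n,j)<\varepsilon$. This is a contradiction.\QED

It follows that all but countably many $\xi$ satisfy $\delta(\xi,j)=0$ for
every $j\ge2$. Fix such a $\xi$. For each $j\ge2$ choose
$D_j=\{f_{0,j},\ldots,f_{j-1,j}\}\subseteq K$ with $\Phi_\xi(f_{i,j})=y_i$ and
$w(D_j)<2^{-j}$. Since $\sum_j\int\osc_{D_j}\,d\mu<\infty$, there is a null set
$N$ such that $\osc_{D_j}(x)\to0$ for every $x\notin N$.

Take a free ultrafilter $\mathcal U$ on $\omega$. For $i\in\omega$ let
$g_i\in K$ be the limit of $f_{i,j}$ as $j$ runs along $\mathcal U$. Then
$\Phi_\xi(g_i)=y_i$, and $g_i(x)=g_0(x)$ for all $x\notin N$. Let $L$ be the
closure of $\{g_i:i\in\omega\}$ in $K$. Every member of $L$ agrees with $g_0$
outside $N$, so $L$ is flat. The set $\Phi_\xi[L]$ is closed and contains every
$y_i$, so it is $Y$.\QED

This yields the following characterization.

\begin{theorem}\label{flat}
For a compact set $K\subseteq\Lo$, conditions (1) and (2) are equivalent:
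\begin{enumerate}
\item some compact subset of $K$ maps continuously onto $2^{\omega_1}$,
\item some flat compact subset of $K$ maps continuously onto $2^{\omega_1}$.
\end{enumerate}
\end{theorem}
\Proof Only $(1)\to(2)$ needs an argument. The space $Y=2^{\omega_1}$ is
separable by the Hewitt--Marczewski--Pondiczery theorem, and it is homeomorphic
to $Y^{\omega_1}$. Apply Theorem \ref{coord} to the subset given by (1).\QED

\section{Subsequences and metrizability}

Fremlin \cite{F1} proved that on a perfect probability space every sequence in
$\Lo$ has either an almost everywhere convergent subsequence or a subsequence
with no measurable cluster point. For general measures this is false. Using his
theorem on intersections of nonmeasurable filters, Talagrand \cite{T1} extended
the usual measure on $2^\omega$ so that every free ultrafilter has measure one;
see also \cite{FT}. On that space the coordinate functions have no almost
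everywhere convergent subsequence, although all their cluster points equal $1$
almost everywhere. The next theorem says that a large set of cluster points
must collapse in this way in every such example.

\begin{theorem}\label{tri}
Every pointwise bounded sequence $(f_n)_{n\in\omega}$ in $\Lo$ has at least one
of the following properties:
\begin{enumerate}
\item some subsequence converges almost everywhere,
\item some cluster point in $\R^X$ is not measurable,
\item some flat compact set of cluster points maps continuously onto
$2^{\omega_1}$.
\end{enumerate}
\end{theorem}
\Proof Assume that (1) and (2) fail. Then the cluster points form a compact
subset of $\Lo$. By Lemma \ref{cube} it satisfies the first condition of
Theorem \ref{flat}. The second condition of that theorem is (3).\QED

One cannot prove (3) with $\omega_2$ in place of $\omega_1$. In the example
above the cluster points form a compact space of weight at most $\cc$, and
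under the Continuum Hypothesis no closed subset of it maps onto $2^{\omega_2}$.

\begin{corollary}\label{subseq}
Let $K\subseteq\Lo$ be compact. Suppose that for each $f\in K$ fewer than
$2^{\aleph_1}$ members of $K$ are equal to $f$ almost everywhere. Then every
sequence in $K$ has a subsequence which converges almost everywhere to a member
of $K$.
\end{corollary}
\Proof A sequence in $K$ is pointwise bounded and all its cluster points lie in
$K$. So alternatives (2) and (3) of Theorem \ref{tri} are excluded, and some
subsequence converges almost everywhere. Any cluster point of this subsequence
belongs to $K$ and equals its limit wherever the limit exists.\QED

We can now answer Bellow's question.

\begin{theorem}\label{bellow}
Every compact separated set $K\subseteq\Lo$ is metrizable. On $K$, the topology
of pointwise convergence coincides with the topology of convergence in measure.
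\end{theorem}
\Proof By Corollary \ref{subseq} the metric space $(K,d)$ is compact. It
remains to check that the identity map from $(K,d)$ to $K$ with the pointwise
topology is continuous, for then it is a homeomorphism.

If it is not, there are $f\in K$, a pointwise open neighbourhood $U$ of $f$,
and functions $f_n\in K\setminus U$ with $d(f_n,f)\to0$. Passing to a
subsequence, assume that $f_n\to f$ almost everywhere. The sequence has a
cluster point $g\in K\setminus U$. Then $g\ne f$ and $g=f$ almost everywhere,
which is impossible because $K$ is separated.\QED

The theorem also holds for $\sigma$-finite measures, since a nonzero
$\sigma$-finite measure has the same null sets as some probability measure. We
give two applications to spaces of continuous functions. For a topological
space $Z$, let $C_p(Z)$ be the space of continuous real functions on $Z$ with
the pointwise topology.

\begin{corollary}\label{cp}
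Suppose that $X$ is a topological space, that every continuous real function on
$X$ is $\Sigma$-measurable, and that every nonempty cozero set has positive
measure. Then every compact subset of $C_p(X)$ is metrizable.
\end{corollary}
\Proof Distinct continuous functions differ on a nonempty cozero set. Apply
Theorem \ref{bellow}.\QED

\Definition A finite Borel measure $\nu$ is {\em $\tau$-additive} if
$\nu(\bigcup\mathcal G)=\sup_{G\in\mathcal G}\nu(G)$ for every nonempty upwards
directed family $\mathcal G$ of open sets. A Hausdorff space is {\em pre-Radon}
if every finite $\tau$-additive Borel measure on it is inner regular with
respect to compact sets.
\medskip

Fremlin \cite[462Z]{F2} asks whether $C_p(Z)$ is pre-Radon for every compact
$Z$. The link between this question and Bellow's problem is pointed out in
\cite[463Z]{F2}.

\begin{theorem}
Let $Z$ be a compact space. Every $\tau$-additive Borel probability measure
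$\nu$ on $C_p(Z)$ is inner regular with respect to the sets which are compact
in the supremum norm. In particular $C_p(Z)$ is pre-Radon.
\end{theorem}
\Proof Let $X$ be the complement of the union of all open null subsets of
$C_p(Z)$. By $\tau$-additivity $\nu(X)=1$, and so every nonempty relatively
open subset of $X$ has positive measure. Define a continuous map
$e:Z\to C_p(X)$ by $e(z)(x)=x(z)$. By Corollary \ref{cp} the compact set
$K=e[Z]$ is metrizable. Hence
$$Y=\{h\circ e:\ h:K\to\R\hbox{ is continuous}\}$$
is a separable Banach space in the supremum norm.

Since $e:Z\to K$ is a quotient map, $Y$ consists exactly of the continuous
functions which are constant on the fibres of $e$. Thus $Y$ is closed in
$C_p(Z)$ and $X\subseteq Y$. Closed balls of $Y$ are pointwise closed, and every
norm open subset of $Y$ is a countable union of closed balls. So the two
topologies on $Y$ have the same Borel sets. Therefore $\nu$ is carried by $Y$
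and is a Borel measure for its Polish norm topology. Such a measure is inner
regular with respect to norm compact sets.\QED

\section{Countably compact sets}

This section shows that Theorem \ref{bellow} needs full compactness. We quote
two results. A free ultrafilter $p$ on $\omega$ is a {\em weak P-point} if for
every countable family of free ultrafilters different from $p$, some member of
$p$ belongs to none of them.

\begin{theorem}[Sierpi\'nski \cite{S}]\label{sier}
Let $q$ be a free ultrafilter on a countably infinite set $A$, and let $i<2$.
Every Borel subset of $2^A$ of positive measure, for the usual product measure,
contains a point $y$ with $y^{-1}(i)\in q$.
\end{theorem}

\begin{theorem}[Kunen \cite{K}]\label{kunen}
There are at least $\cc$ weak P-points.
\end{theorem}

The construction below assigns a separate ultrafilter to each sequence, in such
a way that any countably many of them can be given disjoint supports. This
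device comes from Hru\v{s}\'ak, van Mill, Ramos-Garc\'{\i}a and Shelah
\cite{HMRS}.

\begin{theorem}
There are a probability space $(X,\Sigma,\mu)$ and an infinite countably
compact set $K\subseteq\Lo$ whose members are stochastically independent and
take each of the values $0$ and $1$ with probability $1/2$. The set $K$ is
separated and is not metrizable.
\end{theorem}
\Proof There are $\cc$ one-to-one sequences in $\cc$, and each is bounded
because $\cc$ has uncountable cofinality. So we can list them all, with
repetitions, as $(s_\alpha)_{\omega\le\alpha<\cc}$ in such a way that
$\rng(s_\alpha)\subseteq\alpha$. Using Theorem \ref{kunen}, choose weak
P-points $p_\alpha$ by recursion so that the ultrafilters
$$q_\alpha=\{B\subseteq\cc:\ s_\alpha^{-1}[B]\in p_\alpha\}$$
are pairwise distinct. Let
$$X=\bigl\{x\in2^\cc:\ \{\beta:x(\beta)=x(\alpha)\}\in q_\alpha
\hbox{ whenever }\omega\le\alpha<\cc\bigr\}.$$

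\begin{claim}\label{disj}
For every countable $I\subseteq\cc\setminus\omega$ there are pairwise disjoint
sets $A_\alpha\in q_\alpha$, $\alpha\in I$, with
$A_\alpha\subseteq\rng(s_\alpha)$.
\end{claim}
\Proof Fix $\alpha\in I$. Those $q_\beta$, $\beta\in I\setminus\{\alpha\}$,
which contain $\rng(s_\alpha)$ correspond under $s_\alpha$ to free ultrafilters
on $\omega$ different from $p_\alpha$. Since $p_\alpha$ is a weak P-point, there
is $B_\alpha\in q_\alpha$ with $B_\alpha\subseteq\rng(s_\alpha)$ which belongs
to no $q_\beta$ with $\beta\in I\setminus\{\alpha\}$. Enumerate $I$ in order
type at most $\omega$. Obtain $A_\alpha$ from $B_\alpha$ by removing the
finitely many sets $B_\beta$ listed before it.\QED

Let $\lambda$ be the usual measure on the product $\sigma$-algebra of $2^\cc$.

\begin{claim}\label{thick}
The set $X$ meets every set $G$ with $\lambda(G)>0$.
\end{claim}
\Proof The set $G$ depends on a countable set $S$ of coordinates. Enlarging
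$S$, we may assume that $\omega\subseteq S$ and that
$\rng(s_\alpha)\subseteq S$ for all $\alpha\in S\setminus\omega$. Choose a
compact $C\subseteq2^S$ of positive measure such that $x\in G$ whenever
$x\rest S\in C$. Take sets $A_\alpha$, $\alpha\in S\setminus\omega$, as in Claim
\ref{disj}, and put $A_\alpha=\emptyset$ for $\alpha<\omega$.

For $F\subseteq S$ call $u\in2^F$ {\em positive} if the section
$\{v\in2^{S\setminus F}:u\cup v\in C\}$ has positive measure. By Fubini's
theorem, if $u\in2^F$ is positive and $A\subseteq S\setminus F$, then the
$y\in2^A$ for which $u\cup y$ is positive form a Borel set of positive measure.

Enumerate $S$ without repetitions as $(\beta_n)_{n\in\omega}$. We construct
positive functions $\emptyset=u_0\subseteq u_1\subseteq\cdots$ with
$$\dom(u_n)=\bigcup_{m<n}\bigl(\{\beta_m\}\cup A_{\beta_m}\bigr).$$
Given $u_n$, extend it to a positive $u'$ with domain
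$\dom(u_n)\cup\{\beta_n\}$. If $\beta_n<\omega$, put $u_{n+1}=u'$. Otherwise let
$A=A_{\beta_n}\setminus\dom(u')$. As the sets $A_\alpha$ are pairwise disjoint,
$A$ is cofinite in $A_{\beta_n}$, and so $A\in q_{\beta_n}$. By Theorem
\ref{sier} there is $y\in2^A$ such that $u'\cup y$ is positive and
$$\{\beta\in A:\ y(\beta)=u'(\beta_n)\}\in q_{\beta_n}.$$
Put $u_{n+1}=u'\cup y$.

Each $u_n$ has an extension in the closed set $C$, so $u=\bigcup_nu_n$ belongs
to $C$. Any $x\in2^\cc$ extending $u$ lies in $G$ and satisfies the condition
defining $X$ at every $\alpha\in S\setminus\omega$. Define the remaining values
by recursion on $\alpha\in\cc\setminus S$, letting $x(\alpha)$ be the limit of
$x(s_\alpha(n))$ along $p_\alpha$. This is possible because
$\rng(s_\alpha)\subseteq\alpha$. The resulting $x$ lies in $X\cap G$.\QED

By Claim \ref{thick}, the formula $\mu(G\cap X)=\lambda(G)$ defines a
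probability measure on the trace $\Sigma$ of the product $\sigma$-algebra on
$X$. Put $f_\alpha(x)=x(\alpha)$ for $x\in X$, and let
$K=\{f_\alpha:\alpha<\cc\}$. These functions are independent and have the
required distribution. In particular $d(f_\alpha,f_\beta)=1/2$ for
$\alpha\ne\beta$, so $K$ is separated.

Every one-to-one sequence in $K$ has the form
$(f_{s_\alpha(n)})_{n\in\omega}$. By the definition of $X$ it converges to
$f_\alpha$ along $p_\alpha$. Hence $K$ is countably compact. No one-to-one
sequence in $K$ converges pointwise, since it would then converge in measure.
An infinite countably compact space without such a sequence is not
metrizable.\QED

\end{document}
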